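\documentclass[aps,prb,twocolumn,floatfix]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title{Linear specific heat and its first correction in the Gaussian random bond Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The low-temperature specific heat of the Gaussian random bond Ising model is determined rigorously on the square lattice, and on the hypercubic lattice in every dimension $d\geq 2$. It is linear, $C\simeq\gamma T$, with $\gamma=\pi^2\rho/6>0$, where $\rho$ is the density of excited states at zero energy. The first correction is positive and has exponent two: $cT^2\leq C-\gamma T\leq KT^2\log^4(1/T)$, with constants independent of the system size. A term $T^{1+\alpha}$ with $0<\alpha<1$, such as the $T^{1.55}$ law inferred from the graph expansion, therefore occurs neither as the leading term nor as a correction. Nothing is assumed about the number of ground states or the decay of correlations.
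\end{abstract}

\maketitle

\section{Introduction}

The rate at which the specific heat vanishes at zero temperature measures the supply of low-energy excitations. In glasses and spin glasses this rate is usually close to linear~\cite{BY}. The standard explanation~\cite{AHV,Phillips} postulates independent two-level states with a density $\rho$ at zero energy, which gives $C\simeq\pi^2\rho T/6$. In an Ising spin glass~\cite{EA} these states should be droplets, clusters of spins flipped with respect to the ground state~\cite{DMH,FH}. Droplets, however, overlap, interact and can be arbitrarily large, so the law has to be derived from the Hamiltonian. This has been done for chains: see Ref.~[\onlinecite{MLD}], where the form $C=\gamma T+O(T^2)$ is also suggested to be generic.

For the Gaussian model on the square lattice the evidence has been numerical or heuristic. Cheung and McMillan~\cite{CM} found from transfer matrices a density of states that is finite at zero energy and rises linearly. Houdayer and Hartmann~\cite{HH} observed a roughly linear specific heat in simulations down to $T=0.02$, but left its asymptotic form open. Later work~\cite{JLMM,LC} argued that local excitations give a linear term, which dominates the critical one. Dimitrova~\cite{Dimitrova}, in contrast, obtained from a resummed graph expansion the law $C\propto T^{1+\alpha}$ with $\alpha=0.55(8)$, and a density of states vanishing as $\epsilon^\alpha$.

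On the rigorous side, recent work on the model in high dimension~\cite{Overlap} (see also Ref.~[\onlinecite{LargeD}]) uses the fact that the couplings, conditioned on one or two replicas, have a log-concave distribution. With the Brascamp--Lieb inequality~\cite{BL} it shows that the mean of $\log Z$ is concave in the variances of the couplings. At low temperatures this concavity bounds the specific heat by a multiple of $1/T$. We know of no published proof of the linear law for the specific heat in $d\geq2$, or of any result on its correction.

In this paper we prove the linear law and find the sign and the exponent of the first correction. An expansion of the free energy or of the entropy would not suffice for this, since an asymptotic expansion cannot in general be differentiated. We also avoid comparing thermal configurations with the ground state, from which they may be very different. Instead, we compare the specific heat $C$ with the entropy $S$ at the same temperature, and show that $C-S$ is positive and of order $T^2$ up to logarithms. The relation $C=T\,dS/dT$ then determines both. We borrow two tools: the log-concavity just mentioned, and Houdayer's exchange of clusters between two replicas~\cite{Houdayer}.

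Section II defines the model, states the result and writes the specific heat as a sum over contours. Section III constructs local two-level and three-level states. The lower bound on $C-S$ is proved in section IV, and the upper bound in section V. In section VI we deduce the specific heat, relate it to the density of states and take the thermodynamic limit. An inequality in one variable is proved in the Appendix.

\section{Model and replica contours}

Ising spins $s_{\mathbf x}=\pm1$ occupy the $N=L^d$ sites of the box $\{1,\dots,L\}^d$, with $d\geq2$, $L\geq4$ and free boundaries. To a nearest-neighbour bond $b=\langle\mathbf{xy}\rangle$ we assign $\sigma_b=s_{\mathbf x}s_{\mathbf y}$. The energy is
\begin{equation}
H=-\sum_b J_b\sigma_b=-J\cdot\sigma ,
\end{equation}
where the $J_b$ are independent standard Gaussian variables. We regard $\sigma$ as the configuration, so that $s$ and $-s$ are identified. Its Gibbs distribution at $T=1/\beta$ is $\mu(\sigma)=e^{\beta J\cdot\sigma}/Z(J)$. Thermal averages, over one or two independent replicas, are written $\langle\dots\rangle$, and the disorder average is $\E$. The free energy, the entropy and the specific heat per site are
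\begin{equation}
F_L=-\frac TN\E\log Z,\quad S_L=-\frac{dF_L}{dT},\quad C_L=T\frac{dS_L}{dT}.
\end{equation}
Thus $NS_L=\E\,\mathcal S$, where $\mathcal S$ is the Shannon entropy of $\mu$, and $NC_L=\beta^2\E\Var_\mu H$. Let $\mathcal N(\epsilon)$ be the number of excited configurations with energy at most $\epsilon$ above the ground state. The density of states at zero energy is
\begin{equation}\label{rho}
\rho_L=\lim_{\epsilon\to0}\frac{\E\,\mathcal N(\epsilon)}{N\epsilon}.
\end{equation}
Throughout, $\ell=\log(1/T)$. The letters $c,K$ denote positive constants that depend only on $d$ and may change from line to line. The constants implied in $O(\dots)$ also depend only on $d$.

\medskip
\noindent\textbf{Theorem.} \emph{There is $T_0>0$, depending only on $d$, such that for all $L\geq4$ and $0<T\leq T_0$,}
\begin{equation}\label{main}
cT^2\leq C_L(T)-\gamma_LT\leq KT^2\ell^4,\qquad \gamma_L=\frac{\pi^2}{6}\rho_L .
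\end{equation}
\emph{The same bounds hold for $S_L(T)-\gamma_LT$. As $L\to\infty$, $\gamma_L$ converges to a finite limit $\gamma>0$. The specific heat of the infinite lattice exists for almost every $T\leq T_0$, and wherever it exists it obeys Eq.~(\ref{main}) with $\gamma$ in place of $\gamma_L$.}
\medskip

From now on $T$ is small enough in terms of $d$. A two-level system with splitting $Ty$ is described by the functions
\begin{gather}
p(y)=\frac1{1+e^{-y}},\qquad w(y)=p(y)p(-y)=p'(y),\nonumber\\
h(y)=h_2(p(y)),\qquad g(y)=h(y)/w(y),
\end{gather}
where $h_2(q)=-q\log q-(1-q)\log(1-q)$. Its entropy is $h(y)$ and its heat capacity is $y^2w(y)$. We have $w'=-w\tanh(y/2)$ and $h'=-yw$, so that
\begin{equation}\label{yh}
(yh)'=h-y^2w .
\end{equation}
On the real line $\int w=1$ and $\int y^2w=\int h=\pi^2/3$. Also $g(y)\leq3+|y|$ and $|g'|\leq1$, see the Appendix.

Let $m_b=\langle\sigma_b\rangle$, and let $\chi$ be the thermal covariance matrix of the $\sigma_b$. Define $z_b$ by $\mu(\sigma_b=1)=p(z_b)$. The difference $z_b-2\beta J_b$ does not depend on $J_b$. Integrating over $J_b$ first, we find for any $f\geq0$
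\begin{equation}\label{onebond}
\E\left[(1+|J_b|)f(z_b)\right]\leq T\int f(z)\,dz .
\end{equation}

A \emph{cut} is the set of bonds joining some set of sites to its complement. In a box, the cuts are exactly the sets that contain an even number of bonds of every plaquette. A superscript $\Gamma$ will denote the reversal of signs on a cut $\Gamma$. The map $\sigma\to\sigma^\Gamma$ permutes the configurations, hence $Z(J^\Gamma)=Z(J)$. Call two bonds adjacent if they lie on a common plaquette. Every connected component of a cut is then a cut.

Two replicas $\sigma,\sigma'$ differ on a cut. We call its components the \emph{contours} of the pair. For a contour $\Gamma$, let $v_\Gamma$ be the vector equal to $\sigma-\sigma'=2\sigma$ on $\Gamma$ and to zero elsewhere, and put $y_\Gamma=\beta J\cdot v_\Gamma$. Exchanging the replicas on $\Gamma$ preserves $\sigma+\sigma'$, and so the weight of the pair~\cite{Houdayer}. It reverses $v_\Gamma$ and leaves the vectors of the other contours unchanged. The cross terms in $2\chi=\langle(\sigma-\sigma')(\sigma-\sigma')^{\mathsf T}\rangle$ therefore cancel, as in exchange-cluster estimators~\cite{Hasenbusch}:
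\begin{equation}\label{contours}
\chi=\frac12\Big\langle\sum_\Gamma v_\Gamma v_\Gamma^{\mathsf T}\Big\rangle,\qquad
NC_L=\frac12\E\Big\langle\sum_\Gamma y_\Gamma^2\Big\rangle .
\end{equation}

Now condition on $\sigma$ and $\sigma'$, as in Ref.~[\onlinecite{Overlap}]. This fixes the contours, and the couplings acquire a density proportional to $e^{-U}$, where
\begin{equation}
U(J)=\tfrac12|J|^2-\beta J\cdot(\sigma+\sigma')+2\log Z(J).
\end{equation}
The Hessian $U''=1+2\beta^2\chi$ is positive definite. For such a density the Brascamp--Lieb inequality (Theorem 4.1 of Ref.~[\onlinecite{BL}]) bounds the variance of a Lipschitz function $f$ by the mean of $\nabla f\cdot(U'')^{-1}\nabla f$. Since $\sigma+\sigma'$ vanishes on a contour $\Gamma$, we have $U(J^\Gamma)=U(J)$. Hence $\psi(y_\Gamma)$ has conditional mean zero for every odd Lipschitz $\psi$. We apply the inequality to it, sum over the contours and average over the replicas:
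\begin{gather}
\E\Big\langle\sum_\Gamma\psi(y_\Gamma)^2\Big\rangle\leq
\E\Big\langle\sum_\Gamma\psi'(y_\Gamma)^2X_\Gamma\Big\rangle,\label{BLeq}\\
X_\Gamma=\beta^2\,v_\Gamma\cdot(1+2\beta^2\chi)^{-1}v_\Gamma .\nonumber
\end{gather}
For any $b\in\Gamma$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{Xone}
X_\Gamma\geq\frac{4\beta^2}{1+2\beta^2\chi_{bb}}\geq1 .
\end{equation}

We need one more consequence of the conditioning. Let $b=b(\Gamma)$ be the first bond of $\Gamma$ in a fixed enumeration. Then $\partial U/\partial J_b=J_b+2\beta m_b$ and $\partial y_\Gamma/\partial J_b=2\beta\sigma_b$. For a bounded Lipschitz $\psi$, integration by parts in $J_b$ shows that $\psi'(y_\Gamma)-\sigma_bm_b\psi(y_\Gamma)$ has the same conditional mean as $T\sigma_bJ_b\psi(y_\Gamma)/2$. The replicas differ on a given bond $b$ with thermal probability $2w(z_b)$, so Eq.~(\ref{onebond}) gives
\begin{multline}\label{parts}
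\Big|\E\Big\langle\sum_\Gamma\left[\psi'(y_\Gamma)-\sigma_{b(\Gamma)}m_{b(\Gamma)}\psi(y_\Gamma)\right]\Big\rangle\Big|\\
\leq KNT^2\sup|\psi| .
\end{multline}

\section{Finite density of one-site and three-level states}

In this section we enclose two spins in a rigid shell and tune their couplings. A related heuristic argument for one spin was given in Ref.~[\onlinecite{PRS}], and the local fields were studied numerically in Ref.~[\onlinecite{BKS}].

Let $\mathbf e$ be the last lattice unit vector. Take the sites $\mathbf x'$ and $\mathbf x=\mathbf x'+\mathbf e$, and let $Q$ be the block of $3^{d-1}\times4$ sites centred on them. At least $cN$ such blocks lie in the box. The shell $Q\setminus\{\mathbf x',\mathbf x\}$ is connected, and we fix a spanning tree of it. The pair is \emph{caged} if the couplings on the tree exceed $6d|Q|+1$, while all other couplings with an end in $Q$ are at most $3$ in modulus.

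Suppose that the pair is caged and that a tree bond has $\sigma=-1$. Flipping the part of the tree on one side of this bond changes no other tree bond and at most $2d|Q|$ weak bonds. It lowers the energy by at least $2$. The spins of the shell are therefore aligned in the ground state, and at temperature $T$ they are aligned with probability at least $1-|Q|e^{-2\beta}$.

Let $b'$ join $\mathbf x'-\mathbf e$ to $\mathbf x'$, and let $b$ join $\mathbf x'$ to $\mathbf x$. Given an aligned shell, the variables $(\sigma_{b'},\sigma_b)$ are independent of the spins outside the pair, and have the energy
\begin{equation}\label{pair}
-I'\sigma_{b'}-J_b\sigma_b-I\sigma_{b'}\sigma_b .
\end{equation}
Here $I'$ and $I$ are the sums of the couplings joining $\mathbf x'$ and $\mathbf x$ to the shell. The joint density of $(I',J_b,I)$, restricted to the event that the pair is caged, is at least $c$ on $[-3,3]^3$.

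First, for $\epsilon\leq1$, consider a caged pair with
\begin{equation}
2\leq I'\leq3,\quad |J_b|\leq1,\quad |J_b+I|\leq\epsilon/2 .
\end{equation}
This event has probability at least $c\epsilon$. Both states with $\sigma_{b'}=1$ lie below the other two by at least $1$, and they are split by $2|J_b+I|\leq\epsilon$. The energy $\epsilon_{\mathbf x}$ of flipping $s_{\mathbf x}$ in the ground state thus obeys
\begin{equation}\label{onesite}
\Prob(\epsilon_{\mathbf x}\leq\epsilon)\geq c\epsilon .
\end{equation}
On the same event with $\epsilon=T$, the entropy of $s_{\mathbf x}$ conditioned on all other spins is at least $h(1)/2$. By the chain rule, $\mathcal S$ is at least the sum of such conditional entropies over all sites but one. Hence
\begin{equation}\label{Slow}
S_L(T)\geq cT .
\end{equation}

Second, for a small constant $\theta$, consider a caged pair with
\begin{equation}\label{triple}
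1\leq I'\leq2,\quad |J_b-I'|\leq\theta T,\quad |I+I'|\leq\theta T .
\end{equation}
This event has probability at least $c\theta^2T^2$. By Eq.~(\ref{pair}), the three states $(\sigma_{b'},\sigma_b)=(+,+),(+,-),(-,+)$ have energies within $2\theta T$ of $-I'$, and the fourth has energy close to $3I'$. As $\theta,T\to0$, the thermal probability of each of the three tends to $1/3$, uniformly in $L$ and in the couplings on this event.

\section{Excess of the specific heat over the entropy}

In this section we prove that
\begin{equation}\label{lower}
C_L-S_L\geq cT^2 .
\end{equation}
We split $C_L-S_L$ into one term per site, show that each term is non-negative up to a small error, and then use the three-level states.

Order the sites lexicographically, with the last coordinate running fastest. Join every site $\mathbf x$ except the first to an earlier neighbour, taking $\mathbf x-\mathbf e$ when it exists, and call this bond $b=b_{\mathbf x}$. These bonds form a spanning tree, whose values determine $\sigma$. We reveal them in order. Let $\omega$ be the values revealed before $b$, and define $z$, $a$ and $D$ by
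\begin{gather}
\mu(\sigma_b=1|\omega)=p(z),\qquad a=z-z_b,\nonumber\\
z+D=\beta\langle J\cdot\sigma|\omega,+\rangle-\beta\langle J\cdot\sigma|\omega,-\rangle ,
\end{gather}
where $\pm$ is the value of $\sigma_b$. The chain rule for the entropy and the martingale decomposition of the variance read
\begin{equation}
\mathcal S=\sum_{\mathbf x}\langle h(z)\rangle,\quad
\beta^2\Var_\mu H=\sum_{\mathbf x}\langle w(z)(z+D)^2\rangle .
\end{equation}
Therefore
\begin{equation}\label{CminusS}
N(C_L-S_L)=\sum_{\mathbf x}\E\left\langle w(z)\left[(z+D)^2-g(z)\right]\right\rangle .
\end{equation}

Fix $\mathbf x$, $\omega$ and all couplings except $J_b$. Conditioning on $\sigma_b$ removes $J_b$ from the Gibbs distribution. So each of $z$, $z_b$ and $z+D$ equals $2\beta J_b$ plus a constant, and $a$ and $D$ do not depend on $J_b$. Write $J_b=j+Tz/2$. Let $B$ be the sum of the moduli of the other couplings at $\mathbf x$. Flipping $s_{\mathbf x}$ reverses $\sigma_b$ and preserves $\omega$. This shows that both $z$ and $z_b$ are within $2\beta B$ of $2\beta J_b$, so that
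\begin{equation}\label{ranges}
|j|\leq B,\qquad |a|\leq4\beta B .
\end{equation}

The probability of $\omega$ does depend on $J_b$, but in an explicit way:
\begin{equation}
\mu(\omega)w(z)=\mu(\omega|\sigma_b=1)\,p(z-a)\,p(-z).
\end{equation}
The first factor on the right is independent of $J_b$. Moreover,
\begin{equation}
(e^a-1)\,p(z-a)\,p(-z)=p(z)-p(z-a).
\end{equation}
As a measure in $z$, the weight $e^{-J_b^2/2}\mu(\omega)w(z)\,dJ_b$ is thus proportional to the probability distribution
\begin{equation}\label{nu}
\nu(dz)\propto e^{-\lambda z-\tau z^2}\Big(\int_0^1w(z-ta)\,dt\Big)dz,
\end{equation}
with $\lambda=Tj/2$ and $\tau=T^2/8$. Whatever the value of $D$, the mean of $(z+D)^2-g(z)$ under $\nu$ is at least
\begin{equation}\label{Psi}
\Psi(a,\lambda,\tau)=\Var_\nu z-\int g\,d\nu .
\end{equation}
If $B\leq\ell$, then $|\lambda|\leq T\ell/2$ and $|a|\leq4\beta\ell$ by Eq.~(\ref{ranges}). In the Appendix we show that in this range
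\begin{equation}\label{PsiBound}
\Psi\geq\tfrac1{100}\min(a^2,1)-KT^2\ell^2 .
\end{equation}

The event $B>\ell$ has probability at most $KT^4$, and on it the term in Eq.~(\ref{CminusS}) is at least $-\log2$. Conditioning reduces the variance on average, so $\E\langle w(z)\rangle\leq\E\,w(z_b)\leq T$. We obtain
\begin{multline}\label{gain}
N(C_L-S_L)\geq\frac1{100}\sum_{\mathbf x}\E\left\langle w(z)\min(a^2,1)\right\rangle\\-KNT^3\ell^2 .
\end{multline}

Now let $\mathbf x$ belong to a caged pair that satisfies Eq.~(\ref{triple}). Then $\omega$ consists of $\sigma_{b'}$ and of variables that involve only spins outside the pair. As $\theta,T\to0$ we have $z_b\to\log2$, and the probability of $\sigma_{b'}=1$ tends to $2/3$. On that event $z\to0$ in thermal probability, since the conditional probability of a misaligned shell given $\omega$ has mean at most $|Q|e^{-2\beta}$. The contribution of this event to $\langle w(z)\min(a^2,1)\rangle$ therefore tends uniformly to $(\log2)^2/6>1/20$. Fix $\theta$ so small that this contribution exceeds $1/20$ for all small $T$. The sum in Eq.~(\ref{gain}) is then at least $cNT^2$, and Eq.~(\ref{lower}) follows.

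\section{Two-level clusters}

In this section we prove that
\begin{equation}\label{upper}
C_L-S_L\leq KT^2\ell^4 .
\end{equation}
For each sample we extract two-level systems from the Gibbs distribution, and show that they account for both the entropy and the specific heat.

\subsection{Construction}

Let $q_b$ be the smaller of the two probabilities $\mu(\sigma_b=\pm1)$, and $q_{bb'}$ the smaller of $\mu(\sigma_b\sigma_{b'}=\pm1)$. The $q_{bb'}$ obey the triangle inequality, and $|q_b-q_{b'}|\leq q_{bb'}$.

A plaquette $P$ has eight possible bond patterns. It is \emph{branching} if at least three of them have probability above $T^6$, and \emph{simple} otherwise. On a simple plaquette the two most probable patterns, with ties resolved by a fixed rule, carry probability at least $1-6T^6$. They differ on a set $\Delta_P$ of two or four bonds, and
\begin{equation}\label{simple}
\begin{aligned}
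q_b&\leq6T^6\quad\text{for } b\in P\setminus\Delta_P,\\
q_{bb'}&\leq6T^6\quad\text{for } b,b'\in\Delta_P .
\end{aligned}
\end{equation}
A bond is \emph{active} if $q_b>6T^6$. An active bond has $|z_b|\leq6\ell$, so a given bond is active with probability at most $KT\ell$, by Eq.~(\ref{onebond}).

A given plaquette is branching with probability at most $KT^2\ell^2$. To see this, let $J_P$ be its four couplings. For two patterns $\zeta,\zeta'$, the logarithm of the ratio of their probabilities is $\beta J_P\cdot(\zeta-\zeta')$ plus a term independent of $J_P$. If three patterns have probability above $T^6$, two such logarithms lie in $[-6\ell,6\ell]$. Three vertices of a cube are never collinear, so the two linear forms in $J_P$ have a bounded joint density, and the bound follows. These two estimates are analogues of those of Wegner and Minami for random operators~\cite{Wegner,Minami}.

Link two active bonds if they share a simple plaquette, and call the connected components \emph{clusters}. By Eq.~(\ref{simple}), two bonds at most $\beta$ links apart have $q_{bb'}\leq6T^5$. A cluster is \emph{bad} if it has more than $\beta$ bonds, or if one of its bonds lies on a branching plaquette. A cluster is \emph{two-level} if it is not bad and contains a bond with $q_b\geq T^4$. Sums over $A$ will run over the two-level clusters.

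In every bad cluster choose a maximal set of bonds that are pairwise more than $\beta$ links apart, and call them \emph{roots}. A cluster of at most $\beta$ bonds has one root. A cluster of $k>\beta$ bonds has at most $2Tk$ roots, because the balls of radius $\beta/2$ around them are disjoint and contain at least $\beta/2$ bonds each. The total number $n_R$ of roots is thus at most four times the number of branching plaquettes plus $2T$ times the number of active bonds. Hence
\begin{equation}\label{roots}
\E\,n_R\leq KNT^2\ell^2 .
\end{equation}
By construction, every bond $b$ is of at least one of three types:

(i) it belongs to a two-level cluster;

(ii) $q_b\leq T^4$;

(iii) $q_{br}\leq T^4$ for some root $r$.

Let $A$ be a two-level cluster. All its bonds have $q_b\geq T^4-6T^5>12T^6$. Every plaquette $P$ that meets $A$ is simple, and by Eq.~(\ref{simple}) its active bonds are exactly $\Delta_P$. So $A\cap P=\Delta_P$. It follows that $A$ is a connected cut, and that the bonds outside $A$ adjacent to it are inactive. Let $\bar A$ be $A$ together with these bonds.

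We apply a union bound over the inactive bonds of $\bar A$ and over a spanning tree of links in $A$. It gives a pattern $\xi$ on $\bar A$ such that $\sigma$ coincides there with $\xi$ or $\xi^A$, except with a probability $\kappa_A\leq KT^5$. Since $\sigma\to\sigma^A$ is a bijection, these two patterns have the exact probabilities
\begin{equation}\label{twolevel}
(1-\kappa_A)\,p(\pm y_A),\qquad y_A=2\beta\sum_{b\in A}J_b\xi_b .
\end{equation}
In particular $|q_b-p(-|y_A|)|\leq\kappa_A$ for $b\in A$, which implies $|y_A|<5\ell$.

\subsection{Entropy}

Reveal the roots and one bond of each two-level cluster. A root has entropy at most $\log2$, and the bond chosen in $A$ has entropy at most $h(y_A)+h_2(T^4)$. By (i)--(iii), every other bond then has conditional entropy at most $h_2(T^4)\leq KT^3$. This bounds $\mathcal S$ from above.

For the converse, condition on the orbit of $\sigma$ under the flips of the two-level clusters. These cuts are disjoint, so their flips are conditionally independent. Conditioning lowers the entropy on average, and so $\mathcal S\geq\sum_A(1-\kappa_A)h(y_A)$. With Eq.~(\ref{roots}), the two bounds give
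\begin{equation}\label{Sclusters}
NS_L=\E\sum_Ah(y_A)+O(NT^2\ell^2).
\end{equation}

\subsection{Energy fluctuations}

A contour of two replicas is \emph{regular} if it is a two-level cluster $A$, and one replica shows $\xi$ and the other $\xi^A$ on $\bar A$. All other contours are \emph{irregular}. If each replica shows one of these two patterns, then either they agree on $A$, or $A$ is a regular contour. So a bond of $A$ lies in an irregular contour with probability at most $2\kappa_A$. By Eq.~(\ref{twolevel}), for every even function $f$,
\begin{equation}\label{regular}
\Big\langle\sum_{\rm reg}f(y_\Gamma)\Big\rangle=\sum_A2(1-\kappa_A)^2w(y_A)f(y_A).
\end{equation}
For a bond $b$ of a regular contour, the same equation gives
\begin{equation}\label{tanh}
|\sigma_bm_b-\tanh(y_\Gamma/2)|\leq KT^5,\qquad |y_\Gamma|<5\ell .
\end{equation}

Irregular contours may be as large as the system, and their energies need not be small. We control them by showing that the matrix
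\begin{equation}
M=\frac12\Big\langle\sum_{\rm irr}v_\Gamma v_\Gamma^{\mathsf T}\Big\rangle
\end{equation}
is close to a matrix of rank $n_R$. By Eq.~(\ref{contours}), $0\leq M\leq\chi$. Let $u_b$ be the columns of $M^{1/2}$. For a bond of type (i), $|u_b|^2=M_{bb}\leq4\kappa_A\leq4T^4$. For type (ii), $|u_b|^2\leq\chi_{bb}\leq4T^4$. For type (iii), with a suitable sign,
\begin{equation}
|u_b\mp u_r|^2\leq\langle(\sigma_b\mp\sigma_r)^2\rangle\leq4T^4 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto the span of the $u_r$, with $r$ running over the roots. Then
\begin{equation}
\tr[(1-\Pi)M]=\sum_b|(1-\Pi)u_b|^2\leq4dNT^4 .
\end{equation}
Since $\tr(\Pi M)$ is at most the sum of the $n_R$ largest eigenvalues of $M$, the remaining eigenvalues sum to at most $4dNT^4$. Using $M\leq\chi$ again, we find
\begin{align}
\Big\langle\sum_{\rm irr}X_\Gamma\Big\rangle&=\tr\left[2\beta^2M(1+2\beta^2\chi)^{-1}\right]\nonumber\\
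&\leq\tr\left[2\beta^2M(1+2\beta^2M)^{-1}\right]\nonumber\\
&\leq n_R+8dNT^2 .
\end{align}
Together with Eqs.~(\ref{Xone}) and (\ref{roots}), this gives
\begin{equation}\label{irregular}
\E\Big\langle\sum_{\rm irr}1\Big\rangle\leq\E\Big\langle\sum_{\rm irr}X_\Gamma\Big\rangle\leq KNT^2\ell^2 .
\end{equation}

In Eq.~(\ref{BLeq}) take $\psi(y)=\mathrm{sign}(y)\max(|y|-5\ell,0)$. Its derivative vanishes on regular contours, so the right-hand side is bounded by Eq.~(\ref{irregular}). Since $y^2\leq50\ell^2+2\psi(y)^2$, we get $\E\langle\sum_{\rm irr}y_\Gamma^2\rangle\leq KNT^2\ell^4$. Equations (\ref{contours}) and (\ref{regular}) now give
\begin{equation}\label{Cclusters}
NC_L=\E\sum_Ay_A^2w(y_A)+O(NT^2\ell^4).
\end{equation}

It remains to compare the sums in Eqs.~(\ref{Sclusters}) and (\ref{Cclusters}). In Eq.~(\ref{parts}) take $\psi(y)=yg(y)/2$ for $|y|\leq5\ell$, continued by constants outside this interval. Both $|\psi|$ and $|\psi'|$ are at most $K\ell^2$. By Eq.~(\ref{irregular}), the irregular contours contribute $O(NT^2\ell^4)$. For the regular ones we use Eqs.~(\ref{regular}) and (\ref{tanh}), together with the identity
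\begin{equation}
2w\left[\psi'-\psi\tanh(y/2)\right]=(2w\psi)'=h-y^2w,
\end{equation}
which holds for $|y|<5\ell$ by Eq.~(\ref{yh}). The result is
\begin{equation}
\E\sum_A\left[h(y_A)-y_A^2w(y_A)\right]=O(NT^2\ell^4).
\end{equation}
With Eqs.~(\ref{Sclusters}) and (\ref{Cclusters}), this proves Eq.~(\ref{upper}).

\section{Specific heat and density of states}

The relation $C_L=T\,dS_L/dT$ turns Eqs.~(\ref{lower}) and (\ref{upper}) into
\begin{equation}\label{ode}
c\leq\frac{d}{dT}\frac{S_L}{T}=\frac{C_L-S_L}{T^2}\leq K\log^4\frac1T .
\end{equation}
The right-hand side is integrable at zero. Hence $\gamma_L=\lim_{T\to0}S_L/T$ exists, and
\begin{equation}\label{Sresult}
cT^2\leq S_L-\gamma_LT\leq KT^2\ell^4 .
\end{equation}
Adding Eqs.~(\ref{lower}) and (\ref{upper}) gives the inequalities in Eq.~(\ref{main}). By Eq.~(\ref{Slow}) we have $\gamma_L\geq c$, and by Eq.~(\ref{ode}) we have $\gamma_L\leq S_L(T_0)/T_0\leq K$.

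To identify $\gamma_L$ we may now keep $L$ fixed. Take an ordered pair $\sigma\neq\sigma'$. The energy difference $u=J\cdot(\sigma-\sigma')$ has a Gaussian density $f_{\sigma\sigma'}(u)$. It is independent of the projection $J^\perp$ of $J$ onto the hyperplane $u=0$. At the couplings $J^\perp$ the two configurations are degenerate. Almost surely no third one is degenerate with them, again because three vertices of a cube are not collinear. Let $G_{\sigma\sigma'}$ be the event that they are the ground states at $J^\perp$. By dominated convergence the limit in Eq.~(\ref{rho}) exists, and
\begin{equation}
N\rho_L=\sum_{\sigma\neq\sigma'}f_{\sigma\sigma'}(0)\Prob(G_{\sigma\sigma'}).
\end{equation}
Next, $\mu(\sigma)\mu(\sigma')=w(\beta u)W^2$ with $W=\mu(\sigma)+\mu(\sigma')$. Writing the variance of $H$ as a sum over pairs, we get
\begin{equation}
\frac{NC_L}{T}=\frac12\sum_{\sigma\neq\sigma'}\int y^2w(y)f_{\sigma\sigma'}(Ty)\,\E[W^2|u=Ty]\,dy .
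\end{equation}
As $T\to0$ at fixed $y$ and $J^\perp$, the weight $W$ tends to the indicator of $G_{\sigma\sigma'}$. Dominated convergence gives $\gamma_L=\pi^2\rho_L/6$.

Finally we let $L\to\infty$. Removing one bond changes the mean total free energy by at most $\E|J_b|$. Dividing a very large box into boxes of side $L$, one obtains in the usual way a limit $F(T)$, with $|F_L(T)-F(T)|\leq K/L$ for $0\leq T\leq T_0$. Integration of Eq.~(\ref{Sresult}) gives
\begin{equation}\label{Fresult}
cT^3\leq F_L(0)-\tfrac12\gamma_LT^2-F_L(T)\leq KT^3\ell^4 .
\end{equation}
For $L'\geq L$ it follows that $|\gamma_L-\gamma_{L'}|\leq K/(LT^2)+KT\ell^4$. Choosing $T=L^{-1/3}$ for large $L$, we find that $\gamma_L$ has a limit $\gamma\geq c$, and
\begin{equation}\label{rate}
|\gamma_L-\gamma|\leq KL^{-1/3}\log^4L .
\end{equation}
In particular $\rho_L$ converges to $\rho=6\gamma/\pi^2>0$.

The functions $S_L$ are uniformly Lipschitz on $[0,T_0]$, since $dS_L/dT=C_L/T\leq K$. Their integrals converge, so they converge uniformly to a Lipschitz function $S=-dF/dT$. The bounds $cT\leq dS_L/dT-\gamma_L\leq KT\ell^4$, integrated over any interval, pass to the limit. Thus $C=T\,dS/dT$ exists almost everywhere, and wherever it exists
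\begin{equation}\label{Cresult}
cT^2\leq C(T)-\frac{\pi^2}{6}\rho\,T\leq KT^2\log^4\frac1T .
\end{equation}
This completes the proof of the theorem. At every $T\leq T_0$, without exception, all limit points of $C_L(T)$ obey Eq.~(\ref{Cresult}) as well.

\section{Discussion}

The specific heat of the Gaussian random bond Ising model is $C=\gamma T+T^{2+o(1)}$ in every dimension $d\geq2$. The model of independent two-level states gives the exact coefficient $\gamma$, and the limits $T\to0$ and $L\to\infty$ of $C_L/T$ commute. By Eq.~(\ref{rate}), $\gamma$ is determined by the lowest excitations of finite samples. None of this depends on whether there is a spin glass phase at positive temperature.

The law $C\propto T^{1.55}$ of Ref.~[\onlinecite{Dimitrova}] is therefore not asymptotic. Equation (\ref{onesite}) shows that the density of one-site states does not vanish either. The argument for its vanishing in Ref.~[\onlinecite{Dimitrova}] averages the flip energy over the outer couplings before counting the states, and the distribution of this average need not be that of the flip energy. The fitted exponent may well reflect a crossover, since a linear term plus a positive quadratic term has a logarithmic slope between one and two. Our constants are too crude to test this in the fitted range $6<\beta<20$.

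The quadratic term is absent in the chain, whose bonds are independent two-level systems with $C=\gamma T+O(T^3)$. In our proof it comes from the three-level states of section III, which require loops. For $d\geq2$, the internal energy exceeds $F(0)+\gamma T^2/2$ by at least $cT^3$. The formal symmetry between $T\to-T$ and $J\to-J$, invoked in the zero-temperature extrapolation of Ref.~[\onlinecite{Chilin}], thus does not make the expansion of the energy even in $T$.

The logarithms in the upper bound come from the thresholds in section V. We expect that they can be removed, and that $(C-\gamma T)/T^2$ has a limit. Neither statement is proved here.

\appendix

\section{}

We prove Eq.~(\ref{PsiBound}) for $|\lambda|\leq T\ell/2$, $|a|\leq4\beta\ell$ and $\tau=T^2/8$. Explicitly,
\begin{align}
g(z)&=(1+e^z)\log(1+e^{-z})+(1+e^{-z})\log(1+e^z),\nonumber\\
g'(z)&=e^z\log(1+e^{-z})-e^{-z}\log(1+e^z),\nonumber\\
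g''(z)&=e^z\log(1+e^{-z})+e^{-z}\log(1+e^z)-1\nonumber\\
&=\int_0^1\frac{(1-t^2)\,dt}{1+t^2+2t\cosh z}\leq2\log2-1 .
\end{align}
The derivative $g'$ is a difference of two numbers in $(0,1)$. Hence $|g'|\leq1$ and $g(z)\leq4\log2+|z|\leq3+|z|$. The reflection $z\to-z$ in Eq.~(\ref{nu}) gives
\begin{equation}\label{reflect}
\Psi(a,\lambda,\tau)=\Psi(-a,-\lambda,\tau).
\end{equation}

Let first $\lambda=\tau=0$. Then $\nu$ is the distribution of $Y+ta$, where $Y$ has density $w$ and $t$ is independent and uniform on $[0,1]$. Its variance is $\pi^2/3+a^2/12$. The mean of $g(Y)$ is $\int h=\pi^2/3$, and the mean of $g'(Y)$ is zero. By Taylor's formula, $\int g\,d\nu\leq\pi^2/3+(2\log2-1)a^2/6$. Therefore
\begin{equation}
\Psi(a,0,0)\geq\frac{3-4\log2}{12}\,a^2\geq\frac{a^2}{60}.
\end{equation}

Suppose that $|a|\leq2000$. For these $a$, and for $|\lambda|\leq1/2$ and $0\leq\tau\leq1$, the function $\Psi$ has bounded derivatives up to second order, because $w$ and its derivatives decay as $e^{-|z|}$. By Eq.~(\ref{reflect}), $\partial_\lambda\Psi(0,0,0)=0$. So $|\partial_\lambda\Psi(a,\lambda,0)|\leq K(|a|+|\lambda|)$, and
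\begin{align}
\Psi(a,\lambda,\tau)&\geq\frac{a^2}{60}-K(|a\lambda|+\lambda^2+\tau)\nonumber\\
&\geq\frac{a^2}{100}-K(\lambda^2+\tau),
\end{align}
with a larger $K$ in the second line. This implies Eq.~(\ref{PsiBound}).

By Eq.~(\ref{reflect}), it remains to treat $2000<a\leq4\beta\ell$. The density of $\nu$ is proportional to $[p(z)-p(z-a)]e^{-V(z)}$, where $V=\lambda z+\tau z^2$. Let $\delta(z)$ be the distance from $z$ to $[0,a]$. The factor in brackets is at least $1/3$ on $[0,a]$, and at most $e^{-\delta(z)}$ everywhere. On $[0,a]$ we have $|V'|\leq2T\ell\leq1/2$. Let $V_0$ be the minimum of $V$ on this interval. By convexity, $V(z)\geq V_0-\delta(z)/2$ for all $z$.

Put $R=\min(a,\beta/(2\ell))\geq2$. We have $V\leq V_0+1$ on a subinterval of $[0,a]$ of length $R$, so the normalization integral is at least $Re^{-V_0}/9$. The density of $\nu$ is therefore at most $(9/R)e^{-\delta(z)/2}$. A density bounded by $9/R$ has variance at least that of the uniform distribution on an interval of length $R/9$, which is $R^2/972$. The mean of $\delta(z)$ is at most $72/R\leq36$, so that $\int g\,d\nu\leq a+39$. We obtain
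\begin{equation}
\Psi\geq\frac{R^2}{972}-a-39 .
\end{equation}
If $R=a$, this exceeds $1$ because $a>2000$. If $R=\beta/(2\ell)$, it exceeds $1$ for small $T$ because $a\leq4\beta\ell$. Equation (\ref{PsiBound}) follows in both cases.

\begin{thebibliography}{99}
\bibitem{BY} K. Binder and A. P. Young, Rev. Mod. Phys. \textbf{58}, 801 (1986).
\bibitem{AHV} P. W. Anderson, B. I. Halperin, and C. M. Varma, Philos. Mag. \textbf{25}, 1 (1972).
\bibitem{Phillips} W. A. Phillips, J. Low Temp. Phys. \textbf{7}, 351 (1972).
\bibitem{EA} S. F. Edwards and P. W. Anderson, J. Phys. F \textbf{5}, 965 (1975).
\bibitem{DMH} C. Dasgupta, S.-k. Ma, and C.-K. Hu, Phys. Rev. B \textbf{20}, 3837 (1979).
\bibitem{FH} D. S. Fisher and D. A. Huse, Phys. Rev. B \textbf{38}, 386 (1988).
\bibitem{MLD} C. Monthus and P. Le Doussal, Eur. Phys. J. B \textbf{41}, 535 (2004).
\bibitem{CM} H.-F. Cheung and W. L. McMillan, J. Phys. C \textbf{16}, 7033 (1983).
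\bibitem{HH} J. Houdayer and A. K. Hartmann, Phys. Rev. B \textbf{70}, 014418 (2004).
\bibitem{JLMM} T. J\"org, J. Lukic, E. Marinari, and O. C. Martin, Phys. Rev. Lett. \textbf{96}, 237205 (2006).
\bibitem{LC} P. H. Lundow and I. A. Campbell, arXiv:1506.07141.
\bibitem{Dimitrova} O. Dimitrova, \emph{Zero-temperature criticality in the Gaussian random bond Ising model on a square lattice}, arXiv:1104.0037.
\bibitem{Overlap} \emph{The local overlap law for the Edwards-Anderson model in high dimension}, arXiv:2612.47098, Sec.~4.
\bibitem{LargeD} \emph{The Edwards-Anderson model in large dimension}, arXiv:2612.39737.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, J. Funct. Anal. \textbf{22}, 366 (1976).
\bibitem{Houdayer} J. Houdayer, Eur. Phys. J. B \textbf{22}, 479 (2001).
\bibitem{Hasenbusch} M. Hasenbusch, arXiv:1512.02491.
\bibitem{PRS} M. Picco, F. Ritort, and M. Sales, Phys. Rev. B \textbf{67}, 184421 (2003).
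\bibitem{BKS} S. Boettcher, H. G. Katzgraber, and D. Sherrington, J. Phys. A \textbf{41}, 324007 (2008).
\bibitem{Wegner} F. Wegner, Z. Phys. B \textbf{44}, 9 (1981).
\bibitem{Minami} N. Minami, Commun. Math. Phys. \textbf{177}, 709 (1996).
\bibitem{Chilin} C. Chilin, E. Marinari, V. Mart\'in-Mayor, G. Parisi, J. J. Ruiz-Lorenzo, and D. Yllanes, arXiv:2606.07197, Sec.~3.3.1.
\end{thebibliography}

\end{document}
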